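\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Ra}{\mathbb R_{\mathrm{alg}}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cPa}{\mathcal P^n_{\mathrm{alg}}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\oO}{\operatorname{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ner}{Ner}

\begin{document}

\title{Motion Invariant Valuations and Hilbert's Third Problem}
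\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Without regularity assumptions, we classify the motion invariant valuations of degree greater than $n/2$ on polytopes in $\R^n$, and all motion invariant valuations on algebraic polytopes. It follows that, in every dimension, volume and the Dehn invariants characterize the equidecomposability of algebraic polytopes, and that of arbitrary polytopes after multiplication by a cube.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cP^n$ be the set of nonempty convex polytopes in $\R^n$ and let $M$ be a rational vector space, for example $\R$. A \emph{valuation} is a map $\Phi\colon\cP^n\to M$ with
\[
 \Phi(P\cup Q)+\Phi(P\cap Q)=\Phi P+\Phi Q
\]
whenever $P$, $Q$ and $P\cup Q$ belong to $\cP^n$. It is \emph{motion invariant} if it takes equal values on congruent polytopes, and it has \emph{degree} $q$ if $\Phi(mP)=m^q\Phi P$ for all positive integers $m$. Every motion invariant valuation is a sum of such valuations of degrees $0,\dots,n$. Hadwiger \cite{Had} characterized the intrinsic volumes among continuous valuations on convex bodies, and Knoerr \cite{Kno} has recently treated measurable valuations on polytopes.

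One aim of the theory is to obtain such classifications from the symmetry alone. For the special linear group this has largely been achieved. Following Ludwig \cite{Lud} and Haberl \cite{Hab}, Parapatits \cite{Par} showed that every $\operatorname{SL}(n)$-contravariant $L_p$-Minkowski valuation on polytopes, $n\ge3$, is given by an explicit sum over facets, assuming neither continuity nor homogeneity. See \cite{LR,TLL} for scalar and function valued results of this kind. For the group of motions the corresponding question is much older, because it contains Hilbert's third problem. Again one expects every valuation to be a sum over faces.

To describe these sums, let $\cS_d$ be the rational vector space generated by the $d$-dimensional polyhedral convex cones, modulo congruence and dissection. Let $\cH_d$ be its quotient by the classes of cones that contain a line. With $N(P,F)$ denoting the normal cone of $P$ at the face $F$, put
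\[
 \Delta_qP=\sum_{\dim F=q}\vol_q(F)\otimes[N(P,F)]\ \in\ \R\otimes_\Q\cS_{n-q},\qquad 1\le q\le n .
\]
The image $D_qP$ of $\Delta_qP$ in $\R\otimes_\Q\cH_{n-q}$ is the $q$-th \emph{Dehn invariant}. Thus $D_n$ is the volume, and for $n=3$ the map $D_1$ is Dehn's classical invariant up to sign. Interior angles give equivalent invariants, since polarity induces an automorphism of $\cH_d$.

Each $D_q$ vanishes on lower dimensional polytopes. It therefore extends additively to \emph{polyhedra}, that is, to finite unions of $n$-dimensional convex polytopes. Two polyhedra are \emph{equidecomposable} if they can be dissected into finitely many pairwise congruent polytopes. In this case their Dehn invariants agree. The converse was proved by Sydler \cite{Syd} for $n=3$ and by Jessen \cite{Jes} for $n=4$. For $n\geq5$ it is the generalized third problem of Hilbert (see \cite{Dup2,Gon,MS,Sah}). To our knowledge it has been open even for polytopes with rational vertices.

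Our first main theorem settles the classification in the upper half of the degrees. It also shows that the Dehn invariants are complete in every dimension, up to a cube factor.

\begin{theorem*}
\begin{enumerate}[(i)]
\item Let $q$ be an integer with $n/2<q\le n$. A map $\Phi\colon\cP^n\to M$ is a motion invariant valuation of degree $q$ if and only if there is an additive map $\varphi\colon\R\otimes_\Q\cS_{n-q}\to M$ with
\[
 \Phi P=\varphi(\Delta_qP)\qquad\text{for all }P\in\cP^n .
\]
\item Two polyhedra $P,Q$ in $\R^n$ have the same invariants $D_1,\dots,D_n$ if and only if $P\times[0,1]^{n-1}$ and $Q\times[0,1]^{n-1}$ are equidecomposable.
\end{enumerate}
\end{theorem*}

For algebraic polytopes neither the restriction on the degree nor the cube is needed. Write $\Ra$ for the field of real algebraic numbers and $\cPa$ for the set of convex polytopes with vertices in $\Ra^n$. Define $\cS_d(\Ra)$ like $\cS_d$, but over $\Ra$. On $\cPa$ we regard $\Delta_q$ as a map to $\Ra\otimes_\Q\cS_{n-q}(\Ra)$. A polyhedron \emph{has algebraic normals} if it can be dissected into convex polytopes whose facets all have normal vectors in $\Ra^n$. This includes all polyhedra with rational or algebraic vertices.

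\begin{theorem*}
\begin{enumerate}[(i)]
\item A map $\Phi\colon\cPa\to M$ is a motion invariant valuation if and only if there are $c\in M$ and additive maps $\varphi_q\colon\Ra\otimes_\Q\cS_{n-q}(\Ra)\to M$ with
\[
 \Phi P=c+\varphi_1(\Delta_1P)+\dots+\varphi_n(\Delta_nP)\qquad\text{for all }P\in\cPa .
\]
These data are uniquely determined by $\Phi$.
\item Two polyhedra in $\R^n$ with algebraic normals are equidecomposable if and only if they have the same invariants $D_1,\dots,D_n$.
\end{enumerate}
\end{theorem*}

We do not prove that the cube can be cancelled for arbitrary real polyhedra. By the first theorem, this cancellation is exactly what remains of the Euclidean problem.

The proofs use the homological approach to scissors congruence of Dupont and Sah \cite{Dup1,Dup2,DS}. McMullen's description of the polytope algebra reduces both theorems to the homology of discrete orthogonal groups with coefficients in exterior powers. Over $\Ra$ the relevant homology vanishes by a known theorem on arithmetic groups. Over $\R$ it does not vanish. Its relation to differential forms of the field $\R$ underlies the proof of Sydler's theorem in \cite{DS}, and is predicted in higher dimensions in \cite{Gon}. We show that in the stable range it forms a free commutative algebra whose generators come from the plane, and that this allows all obstructions to be removed at once. The idea of computing stable twisted homology on a category of quadratic spaces is due to Djament and Vespa \cite{DV}.

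\section{Preliminaries}

Throughout, $k$ is $\R$ or $\Ra$. A Euclidean space is a finite dimensional $k$-vector space with a positive definite inner product. It is isometric to some $k^n$, whose orthogonal group $\oO(n)$ is regarded as a discrete group. Tensor products without subscript are taken over $\Q$. Exterior powers $\Lambda^j$ without subscript are taken over $k$.

For a Euclidean space $L$, let $\Sigma(L)$ be the rational span of the indicator functions of polyhedral convex cones in $L$, modulo the span of those of lower dimensional cones. In particular $\Sigma(\{0\})=\Q$. The space $\cS_d(k)$ is the space of coinvariants $\Sigma(k^d)_{\oO(d)}$. Orthogonal products of cones turn $\cS(k)=\bigoplus_d\cS_d(k)$ into a commutative algebra. If $\lambda$ denotes the class of a full line, then
\[
 \cH_d(k)=\cS_d(k)/\lambda\,\cS_{d-1}(k).
\]
We omit the field when it is $\R$.

Let $F$ be a functor from a small category $\mathcal C$ to rational vector spaces. Its homology $H_*(\mathcal C;F)$ is that of the standard complex
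\[
 C_p(\mathcal C;F)=\bigoplus_{c_0\to\dots\to c_p}F(c_0).
\]
The group $H_0$ is the colimit of $F$. For a group we obtain group homology, and for a subcategory there is relative homology. Equivalences of categories induce isomorphisms. The functor $\Q[\operatorname{Hom}(c,\cdot)]$ has homology $\Q$, concentrated in degree zero. We use Shapiro's lemma, the K\"unneth formula and the spectral sequences of a double complex as in \cite{Bro}. We also use that the homology of a group vanishes if a central element acts on the coefficients by $-1$.

Let $\cI$ be the category of the spaces $\R^n$, $n\ge0$, and linear isometric embeddings. Let $\cI_m$ be the full subcategory of spaces of dimension at most $m$. Any two embeddings of a space into $\R^m$ differ by an element of $\oO(m)$. Hence
\begin{equation}\label{eq:coinv}
 H_0(\cI_m;F)=F(\R^m)_{\oO(m)} .
\end{equation}
Natural maps $F(V)\otimes F'(V')\to F''(V\oplus V')$, combined with the shuffle map, give a chain map
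\begin{equation}\label{eq:product}
 C_*(\cI;F)\otimes C_*(\cI;F')\to C_*(\cI;F'').
\end{equation}
All products on the homology of $\cI$ are of this form. If the given maps are associative, so is \eqref{eq:product}. If they are commutative with respect to the isometry $V\oplus V'\cong V'\oplus V$, then the product on homology is graded commutative.

Finally, suppose that a nonnegatively graded complex of free modules is exact in degrees at most $r$. Then it is split in these degrees, and so it stays exact there after any change of rings. In particular, quasi-isomorphisms between nonnegatively graded complexes of free modules are preserved by a change of rings.

\section{Valuations}

This section recalls the translation invariant theory. For a Euclidean space $V$ and $0\le j\le d$ put
\[
 K^j_d(V)=\bigoplus_{\substack{L\subseteq V\\ \dim L=d-j}}\Sigma(L)\otimes\Lambda^j(L^\perp).
\]
Note that $K^j_j(V)=\Lambda^jV$, and that $K^j_d(V)=0$ if $d>\dim V$. Define $\delta\colon K^j_d(V)\to K^{j+1}_d(V)$ by
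\[
 \delta([N]\otimes\omega)=\sum_{N'}[N']\otimes(u_{N,N'}\wedge\omega).
\]
Here $N'$ runs through the facets of $N$, and $u_{N,N'}\in L$ is the inner unit normal. This is well defined, because the component belonging to a hyperplane of $L$ records the jump of a function across that hyperplane. Put
\[
 Z_d(V)=\ker\bigl(\delta\colon K^0_d(V)\to K^1_d(V)\bigr).
\]
These constructions are functorial for isometric embeddings. The product
\[
 ([N]\otimes\omega)\cdot([N']\otimes\omega')=[N\times N']\otimes(\omega\wedge\omega')
\]
maps $K^j_d(V)\otimes_k K^{j'}_{d'}(V')$ to $K^{j+j'}_{d+d'}(V\oplus V')$. It is graded commutative with respect to $j$, and $\delta$ is a derivation. We write $\lambda$ also for the element $[k]\otimes1$ of $Z_1(k)$. Passing from cones to their congruence classes defines a multiplicative map
\[
 \sigma\colon Z_d(V)\to k\otimes\cS_d(k).
\]

The next lemma is known in several forms (see \cite{Bri,Dup1,Mor}). We include the short proof.

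\begin{lemma}\label{le:exact}
The following sequence is exact:
\[
 0\to Z_d(V)\to K^0_d(V)\to K^1_d(V)\to\dots\to K^d_d(V)\to0 .
\]
\end{lemma}

\begin{proof}
Any finite family of cones is subdivided by the normal fan of a simple polytope. Indeed, take a suitable zonotope and move its facets slightly by translations. It therefore suffices to treat the subcomplex spanned by the normal cones of one simple polytope $P$ of dimension $n=\dim V$.

Order the rays of its fan and choose generators $a_i$ for them. If a cone is generated by the $a_i$ with $i\in S$, let $a_S$ be their ordered exterior product. The map $\omega\mapsto a_S\wedge\omega/\|a_S\|$ identifies the summand of this cone with $a_S\wedge\Lambda^{d-|S|}V\subseteq\Lambda^dV$. The components of $\delta$ then become inclusions with alternating signs. In particular $\delta^2=0$.

Order the vertices of $P$ by a generic linear function, and filter the complex according to the highest vertex of the face belonging to a cone. Fix a vertex, and denote the generators of its normal cone by $a_1,\dots,a_n$. The faces having this highest vertex correspond to the sets $S$ with $S_0\subseteq S\subseteq\{1,\dots,n\}$, for some fixed $S_0$. The summand of $S$ has the basis $a_R$, where $R\supseteq S$ and $|R|=d$. Thus the graded piece is a direct sum, over $R$, of complexes with basis $\{S:S_0\subseteq S\subseteq R\}$. For $R\ne S_0$ this is the augmented chain complex of a simplex, which is exact. For $R=S_0$ it is concentrated in $j=0$.
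\end{proof}

Let $\Pi(V)$ be the abelian group generated by symbols $[P]$, for the nonempty convex polytopes in $V$, subject to the valuation relation and to translation invariance. With $n=\dim V$ put
\[
 w_q(P)=\sum_{\dim F=q}[N(P,F)]\otimes\vol_q(F),\qquad w=w_0+\dots+w_n .
\]
Minkowski's relation for the facets of each $(q+1)$-face says that $w_q(P)\in Z_{n-q}(V)$. Moreover,
\[
 w_0(P)=[V]\otimes 1,\qquad \sigma w_q=\Delta_q,\qquad w(P\times P')=w(P)\,w(P').
\]
The following theorem is due to McMullen. Injectivity is proved in \cite{McM89} and surjectivity in \cite{McM93,McM96}. See also \cite{Bri} for a treatment over any subfield of $\R$.

\begin{theorem}\label{th:McMullen}
The map $w$ induces an isomorphism of abelian groups
\[
 \Pi(V)\to\Z\cdot[V]\oplus Z_{n-1}(V)\oplus\dots\oplus Z_0(V).
\]
\end{theorem}

Dilation by a positive integer $m$ acts on $Z_{n-q}(V)$ as multiplication by $m^q$. For $q\ge1$, the motion invariant valuations of degree $q$ are therefore exactly the maps
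\begin{equation}\label{eq:universal}
 \psi\circ w_q\qquad\text{with }\psi\colon Z_{n-q}(k^n)_{\oO(n)}\to M\text{ additive}.
\end{equation}
In particular, $\Delta_q$ is such a valuation. For a polyhedron we fix a dissection into convex polytopes and define $w_q$ as the sum over the pieces.

\begin{lemma}\label{le:criterion}
Let $P,Q$ be polyhedra of equal volume in $\R^n$ and let $m\ge n$. Regard $z_d=w_{n-d}(P)-w_{n-d}(Q)$ as an element of $Z_d(\R^m)$. Assume that for $1\le d\le n-1$ there is $z_d'\in Z_{d-1}(\R^{m-1})$ such that $z_d=z_d'\lambda$ in $Z_d(\R^m)_{\oO(m)}$. Then $P\times[0,1]^{m-n}$ and $Q\times[0,1]^{m-n}$ are equidecomposable.
\end{lemma}

\begin{proof}
Let $x\in\Pi(\R^n)$ be the sum of the pieces of $P$ minus the sum of the pieces of $Q$, corrected by a multiple of a point so that $w_0(x)=0$. Let $o\in\Pi(\R)$ be the class of a point and let $e$ be the class of $[0,1]$ minus $o$. Then $w(o)=\lambda$, and $w(e)=[\{0\}]\otimes1$ is the unit. Hence $y=x\times e^{m-n}\in\Pi(\R^m)$ satisfies $w(y)=z_1+\dots+z_{n-1}$.

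By Theorem \ref{th:McMullen} we have $z'_d=w(y_d)$ with $y_d\in\Pi(\R^{m-1})$. By the same theorem and the assumption, $y-\sum_d y_d\times o$ is a sum of elements $gu-u$ with $g\in\oO(m)$ and $u\in\Pi(\R^m)$. Thus $y$ vanishes in the scissors congruence group of $\R^m$, where lower dimensional polytopes are zero. In that group $y$ is the difference of the two products in the statement. By Zylev's theorem (see \cite{Sah}), polyhedra with the same class are equidecomposable.
\end{proof}

\section{$\oO(n)$-Invariance}

Lemma \ref{le:exact} leads from invariant valuations to homology with coefficients in exterior powers. We compute this homology first over $\R$ and then over $\Ra$.

For a real Euclidean space $V$, let $U^j(V)$ be its $j$-th tensor power over $\Q$, and $T^j(V)$ its $j$-th tensor power over $\R$. Then $U^j(V)$ is a free module over the ring $\R^{\otimes j}$, and
\begin{equation}\label{eq:base}
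 T^j(V)=U^j(V)\otimes_{\R^{\otimes j}}\R .
\end{equation}
Below, $\pi$ runs through the partitions of $\{1,\dots,j\}$ into pairs. For odd $j$ there are none. The use of dilations in the next proof follows \cite{Dup1,DS}.

\begin{lemma}\label{le:rational}
Let $j\ge1$.
\begin{enumerate}[(i)]
\item We have $H_p(\cI;U^j)=0$ for $p>0$, and the product gives an isomorphism
\[
 \bigoplus_\pi\bigotimes_{\{a,b\}\in\pi}H_0(\cI;U^2)\to H_0(\cI;U^j).
\]
\item The inner product induces an isomorphism $H_0(\cI;U^2)\to\R$.
\item We have $H_p(\cI,\cI_m;U^j)=0$ for $p\le m-j$.
\end{enumerate}
\end{lemma}

\begin{proof}
An $r$-tuple of vectors in $V$ with a prescribed Gram matrix $g$ is the same as an isometric embedding of $(\R^r/\ker g,g)$ into $V$. The functor $V\mapsto V^r$ is therefore a disjoint union of representable functors. Consequently $H_*(\cI;\Q[V^r])$ is concentrated in degree zero and has the positive semidefinite $r\times r$ matrices as a basis. The same holds on $\cI_m$, with the matrices of rank at most $m$.

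(i) Let $\Ner(V^j)$ be the nerve of the additive group $V^j$. Its $r$-simplices are $rj$-tuples of vectors, and its rational homology is $\Lambda^*_\Q(V^j)$. Let $X$ be the simplicial set of their Gram matrices, so that $X_r$ consists of all positive semidefinite forms on $\R^{rj}$. By the first paragraph there is a spectral sequence
\begin{equation}\label{eq:gram}
 H_p\bigl(\cI;\Lambda^s_\Q(V^j)\bigr)\Longrightarrow H_{p+s}(X;\Q).
\end{equation}

Addition of forms makes $X$ a connected simplicial commutative monoid. Its degreewise group completion $Y$ consists of all symmetric forms. By the group completion theorem \cite{Qui}, the inclusion $X\to Y$ is an isomorphism on homology. Now $Y$ is the symmetric part of $W\otimes_\R W$, where $W=\Ner(\R^j)$. By the Eilenberg--Zilber theorem, the only nonzero homotopy group of $Y$ is $\pi_2=\Lambda^2\R^j$. Hence the Pontryagin ring $H_*(X;\Q)$ is the symmetric algebra over $\Q$ on $\Lambda^2\R^j$, with generators in degree two.

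Multiplication of all vectors by $2$ acts on row $s$ of \eqref{eq:gram} by $2^s$, and on $H_r(X;\Q)$ by $2^r$. Thus the spectral sequence degenerates, and all its terms with $p>0$ vanish. So the edge map
\[
 \bigoplus_sH_0\bigl(\cI;\Lambda_\Q^s(V^j)\bigr)\to H_*(X;\Q)
\]
is bijective. It is multiplicative, since Gram matrices add under orthogonal sums. The left side is therefore the symmetric algebra on its part with $s=2$.

Now let $(t_1,\dots,t_j)\in(\Q^\times)^j$ scale the $j$ summands of $V^j$. The part of $\Lambda^*_\Q(V^j)$ of weight $t_1\cdots t_j$ is $U^j(V)$. The generators of weight $t_at_b$, $a\neq b$, form a copy of $H_0(\cI;U^2)$. Comparing the parts of weight $t_1\cdots t_j$ proves (i).

(ii) If $u$ and $v$ are orthogonal, a reflection shows that the class of $u\otimes v$ is zero. So the $\R\otimes\R$-module $H_0(\cI;U^2)$ is generated by the common class $\epsilon$ of the tensors $e_i\otimes e_i$. The orthogonal vectors $e_1+te_2$ and $te_1-e_2$ give $(1\otimes t-t\otimes1)\epsilon=0$ for all $t\in\R$. The module is thus a quotient of $\R$, and (ii) follows.

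(iii) Replace the chain complex of $\Ner(V^j)$ by the $j$-th tensor power of the chain complex of $\Ner(V)$. It has the same homology, and in degree $r$ it is a sum of copies of $\Q[V^r]$. By the first paragraph, $H_*(\cI,\cI_m;\Q[V^r])=0$ for $r\le m$. Hence the relative version of \eqref{eq:gram} converges to zero in total degrees at most $m$. It degenerates as before, and $U^j$ is a direct summand of $\Lambda^j_\Q(V^j)$.
\end{proof}

Put $B^j=H_*(\cI;\Lambda^j)$. Since $\cI$ has an initial object, $B^0=\R$.

\begin{lemma}\label{le:free}
The algebra $B=\bigoplus_jB^j$ is the free graded commutative $\R$-algebra on the homologically graded vector space $B^2$. In particular $B^j=0$ for odd $j$. Furthermore, $H_p(\cI,\cI_m;\Lambda^j)=0$ for $p\le m-j$.
\end{lemma}

\begin{proof}
By Lemma \ref{le:rational}(i), the product
\[
 \bigoplus_\pi\bigotimes_{\{a,b\}\in\pi}C_*(\cI;U^2)\to C_*(\cI;U^j)
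\]
is a quasi-isomorphism of complexes of free $\R^{\otimes j}$-modules. The change of rings \eqref{eq:base} shows that
\[
 \bigoplus_\pi\bigotimes_{\{a,b\}\in\pi}H_*(\cI;T^2)\to H_*(\cI;T^j)
\]
is an isomorphism, where the tensor products are now over $\R$.

Take coinvariants of the symmetric group, twisted by the sign. On the right we obtain $B^j$. On the left the partitions are permuted transitively. The transpositions inside the pairs replace each factor by $B^2$. Permutations of the pairs are even, so they act on the factors with the Koszul signs only. For even $j$ we thus obtain the graded symmetric power of $B^2$ of order $j/2$.

For $j\geq1$ the last assertion follows from Lemma \ref{le:rational}(iii) by the same change of rings, because $\Lambda^j$ is a direct summand of $T^j$. For $j=0$ it holds since $\cI_m$ contains the initial object.
\end{proof}

\begin{lemma}\label{le:plane}
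The natural map $H_*(\oO(2);\Lambda^2\R^2)\to B^2$ is surjective.
\end{lemma}

\begin{proof}
Identify $\R^2$ with $\C$ and the rotation group with the unit circle $\T$. Since $\Lambda^2$ is a natural direct summand of $T^2$, it suffices to show that
\begin{equation}\label{eq:circle}
 H_*(\T;T^2(\R^2))\to H_*(\cI;T^2)
\end{equation}
is surjective.

Write $\R^e=\R\otimes\R$ and $\C^e=\C\otimes\C$. By Lemma \ref{le:rational}, the complex $C_*(\cI;U^2)$ is a free resolution of the $\R^e$-module $\R$. After conjugating the second factor, we have $U^2(\R^2)=\C^e$, the rotation $z$ acts by $z\otimes z^{-1}$, and the inner product is $x\otimes y\mapsto\operatorname{Re}(xy)$. Let $E=C_*(\T;\C^e)$, and let $\mu\colon E\to\C$ be the augmentation given by multiplication. Then \eqref{eq:circle} is obtained by applying $\Tor^{\R^e}_*(\cdot,\R)$ to $\operatorname{Re}\circ\mu$. As $\operatorname{Re}$ is a split surjection of $\R^e$-modules, we only have to treat $\mu$.

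On complexes of $\C^e$-modules we have
\[
 \Tor^{\R^e}_*(\cdot,\R)=\Tor^{\C^e}_*(\cdot,\C\otimes_\R\C)=\Tor^{\C^e}_*(\cdot,\C)\oplus\Tor^{\C^e}_*(\cdot,\C'),
\]
where $x\otimes y$ acts on $\C'$ by $x\bar y$. The element $i\otimes i$ acts by $-1$ on $\C$ and by $1$ on $\C'$, so $\Tor^{\C^e}_*(\C,\C')=0$. It remains to consider the map
\[
 H_p(\T;\C)=\Tor_p^{\C^e}(E,\C)\to\Tor_p^{\C^e}(\C,\C).
\]
By the Hochschild--Kostant--Rosenberg theorem \cite{Lod}, the target is the space $\Omega^p_{\C/\Q}$ of K\"ahler differential forms. The formula
\[
 (x\otimes y)[z_1|\dots|z_p]\mapsto x\otimes z_1\otimes\dots\otimes z_p\otimes(z_1\cdots z_p)^{-1}y
\]
lifts $\mu$ to a chain map from $E$ to the bar resolution of $\C$. It sends the antisymmetrization of $[z_1|\dots|z_p]$ to a nonzero constant multiple of
\[
 \frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_p}{z_p}.
\]
Every complex number is a sum of elements of $\T$, so these forms span $\Omega^p_{\C/\Q}$.
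\end{proof}

For algebraic numbers we use the following known result; see \cite[Chapter XIII]{BW} and, for more general groups, \cite{BFG,BY}. We recall how it follows from the standard theorems in \cite{BW}.

\begin{theorem}\label{th:arithmetic}
Let $G$ be a simply connected, absolutely almost simple and anisotropic algebraic group over a number field $F$. Let $E$ be a finite dimensional complex representation of the Lie group $G_\infty=G(F\otimes\R)$ without nonzero invariant vectors. Then $H_*(G(F);E)=0$.
\end{theorem}

\begin{proof}
The group $G(F)$ is an increasing union of $S$-arithmetic groups $\Gamma_S$, where $S$ is a finite set of finite places. Each $\Gamma_S$ is a cocompact lattice in $G_S=G_\infty\times\prod_{v\in S}G(F_v)$. By \cite[Chapter XIII]{BW}, the space $H^p(\Gamma_S;E^*)$ is the sum of the continuous cohomology groups $H^p_{ct}(G_S;\rho\otimes E^*)$ over the irreducible constituents $\rho$ of $L^2(\Gamma_S\backslash G_S)$.

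The trivial representation contributes nothing, because $H^*_{ct}(G_\infty;E^*)=0$ by Wigner's lemma. Let $\rho$ be nontrivial. By strong approximation, its local component is nontrivial at each $v\in S$ where $G$ is isotropic. Such a component has no cohomology in degree zero. By the K\"unneth formula, $\rho$ does not contribute in degrees below the number of these places. Since $G$ is isotropic at almost all places, it follows that $H_p(\Gamma_S;E)=0$ for fixed $p$ and all large $S$. Homology commutes with increasing unions.
\end{proof}

\begin{lemma}\label{le:algebraic}
Let $k=\Ra$ and $0<j<m$. Then $H_*(\oO(m);\Lambda^jk^m)=0$.
\end{lemma}

\begin{proof}
For odd $j$ the central element $-\operatorname{id}$ acts by $-1$. So we may assume $m\ge3$. Let $G=\Spin(m)$ be the spin group of $x_1^2+\dots+x_m^2$. Every rotation of $k^m$ is a product of an even number of reflections defined by unit vectors. Hence $G(k)\to\oO(m)$ has finite kernel and an image of index two, and it suffices to prove the vanishing for $G(k)$.

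Passing to the union, we may replace $k$ by a number field $F\subset\R$. The group $G$ is anisotropic over $F$, because $G(\R)$ is compact. The module $\C\otimes\Lambda^j_FF^m$ is the sum of one copy of $\Lambda^j_\C\C^m$ for each embedding of $F$ into $\C$. None of these has a nonzero invariant vector. For $m\neq4$ we can apply Theorem \ref{th:arithmetic}.

For $m=4$ and $j=2$ we have $G=\Spin(3)\times\Spin(3)$, and $\Lambda^2_\C\C^4$ is the sum of the adjoint representations of the two factors. Here we apply the theorem to $\Spin(3)$ and use the K\"unneth formula.
\end{proof}

\section{Main Results on $\cP^n$}

In this section $k=\R$. Put $A_l=H_*(\cI;K^0_l)$ and $A=\bigoplus_lA_l$. This is a graded commutative algebra.

\begin{lemma}\label{le:terms}
We have $A_l=\R\otimes H_*(\oO(l);\Sigma(\R^l))$, and the product gives an isomorphism
\[
 A_{d-j}\otimes_\R B^j\to H_*(\cI;K^j_d).
\]
For $n\ge d$ we have $H_p(\cI,\cI_n;K^j_d)=0$ whenever $p\le n-d$.
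\end{lemma}

\begin{proof}
Consider the category of pairs $(V,L)$ with $L\subseteq V$ and $\dim L=d-j$, whose morphisms are the isometric embeddings that respect the subspaces. Its chain complex with coefficients in $\Sigma(L)\otimes\Lambda^j(L^\perp)$ is $C_*(\cI;K^j_d)$. The orthogonal sum is an equivalence from $\oO(d-j)\times\cI$ to this category. Under it, the condition $\dim V\le n$ corresponds to $\oO(d-j)\times\cI_{n-d+j}$. Now apply the K\"unneth formula and Lemma \ref{le:free}.
\end{proof}

In particular, the part of $A$ of homological degree zero is $\R\otimes\cS$.

\begin{theorem}\label{th:stable}
For $n\ge2d+1$ the map
\[
 \sigma\colon Z_d(\R^n)_{\oO(n)}\to\R\otimes\cS_d
\]
is injective, and its image $\cE_d$ does not depend on $n$. The sum $\cE=\bigoplus_d\cE_d$ is a subalgebra of $\R\otimes\cS$, and there is a homomorphism of graded algebras $\R\otimes\cS\to\cE$ that is the identity on $\cE$.
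\end{theorem}

\begin{proof}
\noindent\textbf{1. Stabilization: }
By Lemma \ref{le:exact} there is a spectral sequence with terms $H_p(\cI,\cI_n;K^j_d)$, $0\le j\le d$, converging to $H_{p-j}(\cI,\cI_n;Z_d)$. If $p-j\le1$, then $p\le d+1\le n-d$, and the term vanishes by Lemma \ref{le:terms}. So the relative homology of $Z_d$ vanishes in degrees zero and one. With \eqref{eq:coinv} we obtain
\begin{equation}\label{eq:stable}
 Z_d(\R^n)_{\oO(n)}\cong H_0(\cI;Z_d).
\end{equation}
Under this isomorphism $\sigma$ is induced by the inclusion $Z_d\subseteq K^0_d$.

\noindent\textbf{2. Spectral sequence: }
Give the double complex $C_p(\cI;K^j_d)$ the total degree $p-j$. By Lemma \ref{le:exact} its homology is $H_*(\cI;Z_d)$. The sum of these complexes over all $d$ is a differential graded $\R$-algebra, by \eqref{eq:product}. Filter it by $j$. For each $d$ this filtration is finite. By Lemma \ref{le:terms}, the resulting multiplicative spectral sequence begins with
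\[
 E_1=A\otimes_\R B .
\]
Its $r$-th differential preserves $d$ and raises $j$ by $r$.

By Lemma \ref{le:free} only even values of $j$ occur. Hence the first differential vanishes, and total degree and homological degree have the same parity. The second differential is an odd derivation $\nabla$ of $A\otimes_\R B$ with $\nabla^2=0$. Since $K^j_d=0$ for $j>d$, we have
\[
 \nabla B=0,\qquad \nabla A_l\subseteq A_{l-2}\otimes_\R B^2,\qquad A_0=\R .
\]

\noindent\textbf{3. The plane: }
We claim that $\nabla\colon A_2\to B^2$ is surjective. Consider the analogous spectral sequence for $d=2$ in which $\cI$ is replaced by the group $\oO(2)$, acting on $K^j_2(\R^2)$. It maps to the one above.

Its column $j=1$ vanishes. Indeed, the reflection in a line $L$ is central in the stabilizer of $L$ and acts by $-1$ on $\Sigma(L)\otimes L^\perp$. Furthermore $Z_2(\R^2)=[\R^2]\otimes\R$, and the normalized angle of a cone defines an equivariant retraction of $K^0_2(\R^2)$ onto this subspace. So the edge map to the column $j=0$ is injective, and nothing survives in the column $j=2$. The second differential is therefore onto $H_*(\oO(2);\Lambda^2\R^2)$. Lemma \ref{le:plane} now proves the claim.

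\noindent\textbf{4. Contraction: }
Choose a homogeneous basis $(b_i)$ of $B^2$ and homogeneous elements $a_i\in A_2$ with $\nabla a_i=b_i$. By Lemma \ref{le:free}, the algebra $A\otimes_\R B$ is free graded commutative over $A$ on the $b_i$. Hence it has an odd derivation $h$ with $hA=0$ and $hb_i=a_i$. Put
\[
 \theta=\nabla h+h\nabla .
\]
This is an even derivation that commutes with $\nabla$ and preserves all gradings. If $J$ denotes the ideal of $A$ generated by the $a_i$, then
\[
 \theta b_i=b_i,\qquad\theta a_i=a_i,\qquad\theta A\subseteq J .
\]
Consequently $\theta$ acts on $J^r/J^{r+1}$ as multiplication by $r$. Since $J^r\cap A_l=0$ for $2r>l$, the operator $\theta$ is diagonalizable on $A$, its eigenvalues are nonnegative integers, and
\begin{equation}\label{eq:split}
 A=\ker(\theta|_A)\oplus J .
\end{equation}

On $A\otimes_\R B^j$ the eigenvalues of $\theta$ are at least $j/2$. Thus $\theta$ is invertible for $j>0$. As it is homotopic to zero, the homology of $\nabla$ vanishes for $j>0$. The third page of the spectral sequence is therefore concentrated in the column $j=0$. It follows that
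\[
 \bigoplus_dH_*(\cI;Z_d)\to A
\]
is injective with image $\ker(\nabla|_A)$.

This image equals $\ker(\theta|_A)$. For if $a\in A$ and $\nabla a=0$, then $\theta a=h\nabla a=0$. Conversely, $\theta a=0$ implies $\theta\nabla a=0$ and hence $\nabla a=0$. So the image is a subalgebra, and by \eqref{eq:split} the projection onto it along $J$ is a homomorphism of graded algebras. Restricting to homological degree zero and using \eqref{eq:stable} completes the proof.
\end{proof}

\begin{corollary}\label{co:valuations}
Let $n/2<q\le n$ and let $\Phi\colon\cP^n\to M$ be a motion invariant valuation of degree $q$. Then $\Phi=\varphi\circ\Delta_q$ for some additive map $\varphi\colon\R\otimes\cS_{n-q}\to M$.
\end{corollary}

\begin{proof}
Write $\Phi=\psi\circ w_q$ as in \eqref{eq:universal}. For $d=n-q$ we have $n\ge2d+1$. By Theorem \ref{th:stable}, the map $\psi$ may be regarded as a $\Q$-linear map on the subspace $\cE_d$ of $\R\otimes\cS_d$. Let $\varphi$ be any $\Q$-linear extension.
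\end{proof}

\begin{corollary}\label{co:cube}
Polyhedra $P,Q$ in $\R^n$ satisfy $D_qP=D_qQ$ for $1\le q\le n$ if and only if $P\times[0,1]^{n-1}$ and $Q\times[0,1]^{n-1}$ are equidecomposable.
\end{corollary}

\begin{proof}
We have $w([0,1])=1+\lambda$, and therefore $D_{q+1}(P\times[0,1])=D_qP$. So equidecomposability of the products implies equality of the invariants.

Conversely, assume that the invariants agree. Put $m=2n-1$, and let $z_d\in Z_d(\R^m)$, $1\le d\le n-1$, be as in Lemma \ref{le:criterion}. By assumption $\sigma z_d=y\lambda$ for some $y\in\R\otimes\cS_{d-1}$. Both $\sigma z_d$ and $\lambda$ belong to $\cE$. Applying the retraction of Theorem \ref{th:stable}, we may therefore assume $y\in\cE_{d-1}$.

Since $m-1\ge2(d-1)+1$, there is $z_d'\in Z_{d-1}(\R^{m-1})$ with $\sigma z_d'=y$. Since $m\geq2d+1$, the injectivity of $\sigma$ gives $z_d=z_d'\lambda$ in $Z_d(\R^m)_{\oO(m)}$. Now Lemma \ref{le:criterion} applies.
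\end{proof}

As $\Delta_q$ is a motion invariant valuation of degree $q$, Corollaries \ref{co:valuations} and \ref{co:cube} establish the first main theorem.

\section{Main Results on $\cPa$}

In this section $k=\Ra$. We identify the members of $\cPa$ with the polytopes in $k^n$. Two of them are congruent in $\R^n$ exactly if they are congruent in $k^n$.

\begin{theorem}\label{th:algebraic}
For $0\le d<n$ the map
\[
 \sigma\colon Z_d(k^n)_{\oO(n)}\to k\otimes\cS_d(k)
\]
is an isomorphism.
\end{theorem}

\begin{proof}
The group $\oO(n)$ acts transitively on the subspaces of a given dimension. Shapiro's lemma and the K\"unneth formula yield
\[
 H_*\bigl(\oO(n);K^j_d(k^n)\bigr)=H_*\bigl(\oO(d-j);\Sigma(k^{d-j})\bigr)\otimes H_*\bigl(\oO(n-d+j);\Lambda^jk^{n-d+j}\bigr).
\]
For $j\ge1$ this vanishes by Lemma \ref{le:algebraic}, because $j<n-d+j$. By Lemma \ref{le:exact}, the inclusion $Z_d(k^n)\subseteq K^0_d(k^n)$ is therefore an isomorphism on homology. In degree zero this is the assertion.
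\end{proof}

\begin{corollary}\label{co:algval}
Every motion invariant valuation $\Phi\colon\cPa\to M$ has a unique representation
\[
 \Phi=c+\varphi_1\circ\Delta_1+\dots+\varphi_n\circ\Delta_n
\]
with $c\in M$ and additive maps $\varphi_q\colon k\otimes\cS_{n-q}(k)\to M$.
\end{corollary}

\begin{proof}
These valuations are the homomorphisms from $\Pi(k^n)_{\oO(n)}$ to $M$. By Theorems \ref{th:McMullen} and \ref{th:algebraic}, the map $P\mapsto(1,\Delta_1P,\dots,\Delta_nP)$ identifies this group with $\Z\oplus\bigoplus_{q=1}^nk\otimes\cS_{n-q}(k)$.
\end{proof}

To return to the real Dehn invariants, we need to know that no information is lost by extending the field.

\begin{lemma}\label{le:Tarski}
The natural map $\cH_d(k)\to\cH_d(\R)$ is injective.
\end{lemma}

\begin{proof}
Let $f$ be a rational combination of indicator functions of cones defined over $k$ whose class in $\cH_d(\R)$ is zero. Then there is an identity
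\[
 f=\sum_ir_i\,(1_{g_iN_i}-1_{N_i})+\sum_is_i\,1_{N_i'}
\]
with $r_i,s_i\in\Q$, real orthogonal matrices $g_i$ and real polyhedral cones $N_i,N_i'$, where each $N_i'$ is lower dimensional or contains a line. Fix the rational coefficients and the number of inequalities defining each cone. The existence of such matrices and cones is then a first order statement about ordered fields with parameters in $k$. Since $k$ is real closed, it also holds over $k$ by the Tarski--Seidenberg principle.
\end{proof}

\begin{corollary}\label{co:algequi}
Let $P,Q$ be polyhedra in $\R^n$ with algebraic normals. If $D_qP=D_qQ$ for $1\le q\le n$, then $P$ and $Q$ are equidecomposable.
\end{corollary}

\begin{proof}
Dissect $P$ and $Q$ into convex polytopes whose normal fans are defined over $k$. For $1\le d\le n-1$, the element $z_d=w_{n-d}(P)-w_{n-d}(Q)$ belongs to $K^0_d(k^n)\otimes_k\R$ and satisfies Minkowski's relations. So it belongs to $Z_d(k^n)\otimes_k\R$.

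By the assumption and Lemma \ref{le:Tarski}, its image in $\R\otimes\cS_d(k)$ is $y\lambda$ for some $y\in\R\otimes\cS_{d-1}(k)$. We now use Theorem \ref{th:algebraic}, tensored with $\R$ over $k$. In dimension $n-1$ it provides $z_d'\in Z_{d-1}(k^{n-1})\otimes_k\R$ with $\sigma z_d'=y$. In dimension $n$ it shows that $z_d-z_d'\lambda$ vanishes in the coinvariants of the orthogonal group of $k^n$. This element then also vanishes in the coinvariants of $Z_d(\R^n)$ under the real orthogonal group. Lemma \ref{le:criterion} with $m=n$ finishes the proof.
\end{proof}

The converse statements are immediate, so Corollaries \ref{co:algval} and \ref{co:algequi} establish the second main theorem.

\begin{remark}
In every dimension, a rational polytope is thus equidecomposable with a cube exactly if $D_1,\dots,D_{n-1}$ vanish on it. For arbitrary real polyhedra, Corollary \ref{co:cube} shows that the Dehn invariants are complete in all dimensions if and only if the equidecomposability of $P\times[0,1]$ and $Q\times[0,1]$ always implies that of $P$ and $Q$.
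\end{remark}

\end{document}
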